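\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{fullpage,amsmath,amssymb,hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\wh}{\widehat}
\newcommand{\cl}[1]{\overline{\langle #1\rangle}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\csupp}{csupp}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introiso}{Theorem \ref{thm:iso}}
\newtheorem*{introcomm}{Theorem \ref{thm:comm}}
\newtheorem*{introout}{Corollary \ref{cor:out}}
\newtheorem*{introHL}{Theorem \ref{thm:HL}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

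\title{Profinite rigidity of RAAGs among special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A_\Gamma$ be a right-angled Artin group with finite outer automorphism group, a condition that holds for almost every finite graph $\Gamma$. We prove that a virtually compact special group with the same finite quotients as $A_\Gamma$ is isomorphic to $A_\Gamma$, and that one whose profinite completion is commensurable with $\wh A_\Gamma$ is commensurable with $A_\Gamma$. Compactness cannot be omitted. We also compute $\Out(\wh A_\Gamma)$.

The main tool is an extension of the Herwig--Lascar theorem from free groups to all virtually special cubulated groups: a finite system of coset equations over convex-cocompact subgroups is solvable as soon as it is solvable in every finite quotient.
\end{abstract}
\maketitle

\section{Introduction}

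A finite simplicial graph $\Gamma$ defines the right-angled Artin group (RAAG)
\[
A_\Gamma=\langle V(\Gamma)\mid uv=vu \text{ for all adjacent } u,v\rangle .
\]
A group is \emph{virtually compact special} if a subgroup of finite index is the fundamental group of a compact special cube complex in the sense of Haglund and Wise \cite{HW08}. This class contains RAAGs, right-angled Coxeter groups, graph braid groups, cubulated hyperbolic groups and fundamental groups of finite-volume hyperbolic $3$-manifolds. Its members virtually embed in RAAGs as virtual retracts, so their profinite completions virtually embed in profinite RAAGs. This is one of the reasons given by Casals-Ruiz, Pintonello and Zalesskii \cite{CPZ25} for their study of centralisers and splittings in profinite RAAGs.

It is natural to ask whether the finite quotients of a RAAG determine it. Kropholler and Wilkes \cite{KW16} proved that they distinguish it from all other RAAGs. Liu \cite{Liu26}, using \cite{CPZ25}, recently proved that they distinguish it from all other Artin groups. In both results the competing group comes with a defining graph, which is then recovered from the finite quotients. Some restriction on the competing group is needed, since Platonov and Tavgen' \cite{PT86} found a finitely generated, infinitely presented subgroup of $F_4\times F_4$ with the same profinite completion as the whole group. Among virtually compact special groups, the completion is known to detect hyperbolicity \cite{WZ17} and hyperbolicity relative to virtually abelian subgroups \cite{Zal24}.

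In this article we recognise almost every RAAG among all virtually compact special groups.

\begin{introiso}[Profinite rigidity]
Let $A_\Gamma$ be a RAAG with $\Out(A_\Gamma)$ finite, and let $G$ be a virtually compact special group. If $\wh G\cong\wh A_\Gamma$, then $G\cong A_\Gamma$.
\end{introiso}

The hypothesis on $\Gamma$ holds for all cycles of length at least five. The proportion of graphs on $n$ labelled vertices that satisfy it tends to $1$ as $n\to\infty$ \cite{CF12}. It is also the hypothesis under which Huang \cite{Hua17} classified RAAGs up to quasi-isometry. Example \ref{ex} shows that the theorem fails if $G$ is only assumed to be a finitely generated subgroup of a RAAG. We do not treat graphs with $\Out(A_\Gamma)$ infinite, nor arbitrary finitely presented groups $G$.

The proof describes every isomorphism $\wh G\to\wh A_\Gamma$, and so gives the following.

\begin{introout}
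If $\Out(A_\Gamma)$ is finite, then $\Out(\wh A_\Gamma)\cong(\wh\Z^\times)^{V(\Gamma)}\rtimes\Aut(\Gamma)$.
\end{introout}

The commensurability class is determined as well.

\begin{introcomm}[Commensurability]
Let $A_\Gamma$ be a RAAG with $\Out(A_\Gamma)$ finite, and let $G$ be a virtually compact special group. If $\wh G$ and $\wh A_\Gamma$ have isomorphic open subgroups, then $G$ and $A_\Gamma$ have isomorphic subgroups of finite index.
\end{introcomm}

These results rest on a local--global principle which needs no hypothesis on a defining graph. Following \cite{She23}, a \emph{virtually special cubulated group} is a group $G$ with a proper cocompact action on a CAT(0) cube complex such that a subgroup of finite index acts freely with special quotient. A subgroup is \emph{convex-cocompact} if it acts cocompactly on some convex subcomplex. A \emph{coset system} in unknowns $\xi_1,\dots,\xi_n$ is a finite set of conditions
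\[
\xi_i^{-1}\xi_j\in aHb,
\]
where the elements $a,b\in G$ and the convex-cocompact subgroup $H$ depend on the condition. It is interpreted in $\wh G$ by replacing each $H$ with its closure.

\begin{introHL}[Herwig--Lascar property]
Let $G$ be a virtually special cubulated group. Every solution in $\wh G$ of a coset system is a limit of solutions in $G$. In particular, a coset system that is solvable in every finite quotient of $G$ is solvable in $G$.
\end{introHL}

For free groups this is the theorem of Herwig and Lascar \cite{HL00}, which is equivalent to a theorem of Ash \cite{Ash91}; see \cite{ABO25}. When the conditions form a single cycle, it says that products of convex-cocompact subgroups are separable. That case is due to Ribes and Zalesskii \cite{RZ93} for free groups and to Shepherd \cite{She24} in general. For rigidity we have to close up all the cycles of $\Gamma$ at once.

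The proof of Theorem \ref{thm:iso} has three steps. Centralisers in profinite RAAGs show that each generator of $A_\Gamma$ is, up to conjugacy and powers, an element of $G$. The local--global principle of Section \ref{sec:HL} allows these elements to be chosen so that they commute as $\Gamma$ prescribes, and Section \ref{sec:rigid} shows that the conjugating elements can then be taken equal. This yields a homomorphism $A_\Gamma\to G$ that induces an isomorphism of completions, and by Section \ref{sec:groth} it is an isomorphism.

\section{Basics on profinite RAAGs and special groups}\label{sec:basic}

This section collects the facts about supports and retractions that are used later. Let $A$ be a RAAG whose graph has vertex set $V$. For $S\subseteq V$, let $A_S$ be the standard subgroup generated by $S$, let $\wh A_S$ be its closure in $\wh A$, and let $r_S\colon\wh A\to\wh A_S$ be the retraction that kills $V\smallsetminus S$. We have $A\cap\wh A_S=A_S$ and $\wh A_S\cap\wh A_T=\wh A_{S\cap T}$, and $\wh A$ is torsion-free \cite[Lemma 3.4, Theorem 3.11]{CPZ25}.

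Write $S^\perp$ for the set of vertices adjacent to every vertex of $S$, and put
\[
N_S=\wh A_S\times\wh A_{S^\perp},\qquad \lk v=\{v\}^\perp,\qquad \st v=\{v\}\cup\lk v.
\]
A non-empty set of vertices is \emph{irreducible} if the subgraph it spans is not a join.

The \emph{support} $\supp(g)$ is the smallest $S$ with $g\in\wh A_S$. The \emph{cyclic support} $\csupp(H)$ of a subset $H$ is the smallest $S$ such that $H$ is conjugate into $\wh A_S$. It exists because a subset of $\wh A_S$ that is conjugate into $\wh A_T$ is conjugate into $\wh A_{S\cap T}$, as one sees by applying $r_S$. If $r_{\{s\}}$ is non-trivial on $H$, then $s\in\csupp(H)$.

The next two lemmas are variants of \cite[Lemma 4.1, Theorem 5.1]{CPZ25}.

\begin{lemma}[Conjugating into a standard subgroup]\label{lem:conj}
Let $H\subseteq\wh A_S$ have cyclic support $S$. If $xHx^{-1}\subseteq\wh A_T$, then $S\subseteq T$ and $x\in\wh A_TN_S$. In particular, the normaliser and the centraliser of $H$ lie in $N_S$.
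\end{lemma}

\begin{proof}
The inclusion $S\subseteq T$ holds by definition. Applying $r_T$ to $xhx^{-1}$ for $h\in H$ shows that $c=r_T(x)^{-1}x$ centralises $H$.

Let $w\notin S\cup S^\perp$ and $B=\wh A_{V\smallsetminus\{w\}}$. The group $\wh A$ is a proper profinite HNN extension of $B$ over $\wh A_{\lk w}$ \cite[Remark 3.9]{CPZ25}, and $H$ fixes the vertices $B$ and $cB$ of the associated profinite tree. The fixed points of $H$ form a subtree \cite[Theorem 4.1.5]{Rib17}. So if $cB\ne B$, then $H$ fixes an edge and is conjugate into $\wh A_{\lk w}$. This would give $w\in S^\perp$. Hence $c\in B$ for every such $w$, that is, $c\in N_S$.
\end{proof}

Thus every non-trivial subgroup of $\cl v$ has centraliser and normaliser equal to $\wh A_{\st v}$.

\begin{lemma}[Irreducible supports]\label{lem:irr}
Let $z\in\wh A_S$ have irreducible cyclic support $S$, and let $C$ be its centraliser in $\wh A_S$. Then every non-trivial element of $C$ has cyclic support $S$, and every closed abelian pro-$p$ subgroup of $C$ is procyclic.
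\end{lemma}

\begin{proof}
Let $1\ne h\in C$ and $T=\csupp(h)\subseteq S$. By Lemma \ref{lem:conj}, $z$ is conjugate into $N_T$. So $S\subseteq T\cup T^\perp$, which forces $T=S$. It follows that $C$ acts freely on the profinite tree associated with any $s\in S$. Hence $C$ is projective (see \cite[Theorem 5.1]{CPZ25}), and its closed pro-$p$ subgroups are free pro-$p$.
\end{proof}

\begin{definition}[Labelled cocycles]\label{def:cocycle}
Let $A$ act on the right on a finite set $Q$. Suppose that elements $c(q,s)\in\cl s$ are given for $q\in Q$ and $s\in V$, and that
\[
c(qt,s)=c(q,s)\quad\text{whenever } t\in\lk s .
\]
These data respect the relations of $A$, so they define a homomorphism $A\to\wh A^{\,Q}\rtimes\mathrm{Sym}(Q)$. Hence $c$ extends to a continuous map $Q\times\wh A\to\wh A$ with $c(q,ab)=c(q,a)c(qa,b)$. We call it a \emph{labelled cocycle}. It is \emph{integral} if $c(q,s)\in\langle s\rangle$ for all $q$ and $s$.
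\end{definition}

A labelled cocycle satisfies $\supp c(q,a)\subseteq\supp(a)$, and an integral one maps $Q\times A$ into $A$.

We identify $A$ with the vertex set of the universal cover of its Salvetti complex. By a \emph{special} complex we mean one whose labelling of edges by hyperplanes defines a local isometry to the Salvetti complex of its crossing graph. Every compact complex that is special in the sense of \cite{HW08} has a finite cover with this property, and the property passes to finite covers \cite[Sections 3 and 4]{HW08}. The fundamental group of a compact special complex is therefore a subgroup $G_0$ as in the next lemma, which is the canonical completion and retraction of \cite[Section 6]{HW08}.

\begin{lemma}[Canonical retraction]\label{lem:rho}
Let $\Omega\subseteq A$ be the vertex set of a convex subcomplex containing $1$, and let $G_0\le A$ preserve $\Omega$ with finitely many orbits. There is a subgroup $K\le A$ of finite index with a retraction $r\colon K\to G_0$, so that the closure of $G_0$ in $\wh A$ is $\wh G_0$. Moreover, there is a continuous map $\rho$ from $\wh A$ to $\wh\Omega=\wh G_0\Omega$ such that:
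\begin{enumerate}
\item $\rho(A)=\Omega$, and $\rho$ is the identity on $\wh\Omega$;
\item $\rho(kx)=r(k)\rho(x)$ for $k\in\wh K$ and $x\in\wh A$;
\item $\supp(\rho(x)^{-1}\rho(y))\subseteq\supp(x^{-1}y)$ for $x,y\in\wh A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be the quotient of the subcomplex by $G_0$, let $Q$ be its vertex set, and let $o\in Q$ be the image of $1$. For $s\in V$, the $s$-edges of $X$ partition $Q$ into circles and segments, possibly of length zero. If an $s$-edge leaves $q$, let $qs$ be its other end and put $c(q,s)=s$. Otherwise $q$ is the last vertex of a segment of some length $j$; let $qs$ be its first vertex and put $c(q,s)=s^{-j}$.

If $s$ and $t$ are adjacent, an $s$-edge and a $t$-edge with a common endpoint span a square, by convexity. So crossing a $t$-edge carries each $s$-circle or $s$-segment isomorphically onto another one. Therefore the permutations $s$ and $t$ commute and $c(qt,s)=c(q,s)$, and we obtain an integral labelled cocycle.

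Put $\rho(x)=c(o,x)$, let $K$ be the stabiliser of $o$, and let $r=\rho|_K$. For $a\in A$, the element $\rho(a)$ is the label of a path in $X$ from $o$ to $oa$, and it equals $a$ if $a\in\Omega$. This shows that $r$ is a retraction onto $G_0$ and gives (1). The cocycle identity gives (2) and (3).
\end{proof}

\begin{lemma}[Parabolic subgroups of special groups]\label{lem:par}
In the situation of Lemma \ref{lem:rho}, write $P(x,T)=x\wh A_Tx^{-1}$.
\begin{enumerate}
\item For $x\in\wh A$ we have $\wh G_0\cap P(x,T)\le P(\rho(x),T)$.
\item For $x\in\Omega$, the group $H=G_0\cap xA_Tx^{-1}$ is finitely generated, and $\wh G_0\cap P(x,T)=\overline H\cong\wh H$.
\item If $x\in\wh\Omega$ and $T$ is the join of $T_1,\dots,T_k$, then $\prod_i(\wh G_0\cap P(x,T_i))$ is open in $\wh G_0\cap P(x,T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $g\in\wh K$ and $gx\in x\wh A_T$, then $r(g)\rho(x)=\rho(gx)\in\rho(x)\wh A_T$. This gives (1). It also shows that, for $x\in\wh\Omega$, the map $r$ retracts $\wh K\cap P(x,T)$ onto $\wh G_0\cap P(x,T)$. For $x\in\Omega$ it retracts $K\cap xA_Tx^{-1}$ onto $H$, and (2) follows.

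For (3), let $g=g_1\cdots g_k\in\wh G_0$ with $g_i\in P(x,T_i)$. The condition that all $g_i$ lie in $\wh K$ is open. When it holds, $g=r(g_1)\cdots r(g_k)$ with $r(g_i)\in P(x,T_i)$, so $g_i=r(g_i)\in\wh G_0$.
\end{proof}

\section{Systems of coset equations}\label{sec:HL}

The aim of this section is Theorem \ref{thm:HL}. We first prove it for standard subgroups of a RAAG $A$, and then transfer it by the canonical retraction. The following projection is similar to Shepherd's imitator homomorphisms \cite{She23}.

\begin{lemma}[Projection to a standard subgroup]\label{lem:proj}
Let $S\subseteq V$, and let $F$ be a finite subset of $\wh A\smallsetminus N_S$. There is a map $\pi\colon\wh A\to\wh A_S$, equal to the identity on $\wh A_S$, such that the element $d=\pi(x)^{-1}\pi(xa)$ has the following properties for all $x,a\in\wh A$:
\begin{enumerate}
\item $\supp(d)\subseteq S\cap\supp(a)$;
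\item $d\in A$ if $a\in A$;
\item $\supp(d)\ne S$ if $x\in F$ and $a\in\wh A_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z\in F$. We claim that $z\notin\wh A_S\wh A_{\lk s}\wh A_S$ for some $s\in S$. Otherwise, for each $s\in S$ we can write $z=a_1ba_2$ with $a_1,a_2\in\wh A_S$ and $b\in\wh A_{\lk s}$. Then $z$ conjugates $h_s=a_2^{-1}sa_2$ to $a_1sa_1^{-1}\in\wh A_S$. The set $\{h_s\mid s\in S\}$ has cyclic support $S$, so $z\in N_S$ by Lemma \ref{lem:conj}. This contradiction proves the claim. Denote the resulting vertex by $s_z$.

By compactness there is an open normal subgroup $M$ of $\wh A$ such that $z\notin M\wh A_S\wh A_{\lk s_z}\wh A_S$ for all $z\in F$. Let $Q=\wh A/M$. Put $c(q,s)=s$ if $s\in S$ and $q$ lies in the image of $\wh A_S\wh A_{\lk s}$, and put $c(q,s)=1$ otherwise. This defines an integral labelled cocycle with values in $\wh A_S$. Let $\pi(x)=c(M,x)$, so that $d=c(xM,a)$. Then (1) and (2) hold.

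On the image of $\wh A_S$ we have $c(q,s)=s$ for all $s\in S$, so $\pi$ is the identity on $\wh A_S$. On the image of $z\wh A_S$ we have $c(q,s_z)=1$, which gives (3).
\end{proof}

\begin{theorem}[Approximation with supports]\label{thm:std}
Let $x_1,\dots,x_n\in\wh A$, and let $N$ be an open normal subgroup of $\wh A$. There are $y_i\in A\cap x_iN$ such that, for all $i,j$,
\[
\supp(y_i^{-1}y_j)\subseteq\supp(x_i^{-1}x_j),\qquad\text{and}\qquad y_i^{-1}y_j=x_i^{-1}x_j\ \text{ if }\ x_i^{-1}x_j\in A.
\]
\end{theorem}

\begin{proof}
A \emph{configuration} is a finite graph $\Theta$ with an element $x_i\in\wh A$ at each vertex $i$. An edge from $i$ to $j$ has \emph{label} $x_i^{-1}x_j$. Its \emph{type} is the support of its label, and it is \emph{discrete} if its label lies in $A$. A \emph{deformation} replaces each $x_i$ by an element of $x_iN$ in such a way that discrete edges keep their labels and each new type is contained in the old one. A deformation of a deformation is a deformation.

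We show that every configuration has a deformation in which all edges are discrete. The theorem follows by taking $\Theta$ complete and translating the result into $A$ by an element of $N$.

Let $n_k$ be the number of non-discrete edges whose type has $k$ elements. We use induction on the \emph{complexity} $(n_{|V|},\dots,n_1)$, ordered lexicographically. Let $e$ be a non-discrete edge, from $i$ to $j$, whose type $S$ has the largest possible size. Left translation does not change labels, so we may assume that $x_i=1$ and $x_j\in\wh A_S$. Let $\mathcal E$ be the set of non-discrete edges of type $S$ whose endpoints carry elements of $N_S$. Note that an edge of type $S$ has either both endpoints in $N_S$ or neither. We have $e\in\mathcal E$.

Suppose first that $i$ and $j$ lie in different components of $\Theta\smallsetminus\mathcal E$. Choose $g\in N\cap\wh A_S$ with $gx_j\in A_S$, and multiply all the elements in the component of $j$ on the left by $g$. Edges outside $\mathcal E$ keep their labels. Labels of edges in $\mathcal E$ stay in $\wh A_S$, because $N_S$ normalises $\wh A_S$. So this is a deformation. It makes $e$ discrete and therefore lowers the complexity.

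Suppose now that $i$ and $j$ are joined by a path in $\Theta\smallsetminus\mathcal E$, whose vertices carry $1=z_0,z_1,\dots,z_\ell=x_j$. Each edge of this path is discrete, or has a type that does not contain $S$, or has type $S$ and endpoints outside $N_S$. Let $\pi$ be given by Lemma \ref{lem:proj} for the set of those $z_k$ that lie outside $N_S$. Remove $e$, and attach a new path from $i$ to $j$ whose vertices carry
\[
1=\pi(z_0),\ \pi(z_1),\ \dots,\ \pi(z_\ell)=x_j .
\]
All new labels lie in $\wh A_S$, and each new edge is discrete or has type strictly contained in $S$. So the new configuration has lower complexity, and by induction it has a deformation with all edges discrete. In that deformation the label of $e$ is a product of elements of $A_S$. Restricting to the old vertices gives the required deformation.
\end{proof}

\begin{corollary}[Approximation in special groups]\label{cor:approx}
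In the situation of Lemma \ref{lem:rho}, let $g_1,\dots,g_n\in\wh G_0$, let $M$ be an open normal subgroup of $\wh G_0$, and let $\Omega_0\subseteq\Omega$ be finite. There are $h_i\in G_0\cap g_iM$, with $h_i=g_i$ whenever $g_i\in G_0$, such that
\[
\supp\big((h_ix)^{-1}h_jx'\big)\subseteq\supp\big((g_ix)^{-1}g_jx'\big)\qquad\text{for all } i,j \text{ and all } x,x'\in\Omega_0 .
\]
\end{corollary}

\begin{proof}
Choose an open normal subgroup $N$ of $\wh A$ with $N\le\wh K$ and $r(N)\le M$. Apply Theorem \ref{thm:std} to the elements $1$, $g_i$ and $g_ix$ for $x\in\Omega_0$, and translate the result so that $1$ is replaced by $1$. Then $g_i$ is replaced by some $k_i\in K\cap g_iN$, equal to $g_i$ if $g_i\in G_0$, and $g_ix$ is replaced by $k_ix$. Put $h_i=r(k_i)$. Since $\rho(k_ix)=h_ix$, Lemma \ref{lem:rho}(3) gives the conclusion.
\end{proof}

To reach arbitrary convex-cocompact subgroups we need a cover in which they do not inter-osculate with hyperplanes. Such covers appear in \cite{She23}; we give the short argument.

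\begin{lemma}[Convex-cocompact subgroups are virtually parabolic]\label{lem:convex}
Let $G$ be a virtually special cubulated group, and let $\mathcal H$ be a finite union of conjugacy classes of convex-cocompact subgroups. There is a normal subgroup $G_1\le G$ of finite index, embedded in a RAAG $A$ with a set $\Omega$ as in Lemma \ref{lem:rho}, such that for each $H\in\mathcal H$ there are $x\in\Omega$ and $T\subseteq V$ with $G_1\cap H=G_1\cap xA_Tx^{-1}$.
\end{lemma}

\begin{proof}
Let $\widetilde X$ be the cube complex, and let $G_0$ be a normal subgroup of finite index with special quotient. Then $\widetilde X$ is a convex subcomplex in the universal cover of the Salvetti complex of a RAAG $A'\ge G_0$. Let $H\in\mathcal H$ act cocompactly on the convex subcomplex $Y\subseteq\widetilde X$. After a translation we may assume that $1\in Y$ and apply Lemma \ref{lem:rho} to $G_0\cap H$ and $Y$. Let $K,r,\rho,c,o$ be as in that lemma and its proof. For $k\in K$ we claim:
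\begin{enumerate}
\item[(a)] if $kY$ meets $Y$, then $k\in H$;
\item[(b)] an edge with an endpoint in $Y$ whose hyperplane crosses $kY$ lies in $Y$.
\end{enumerate}
If $y$ and $ky$ are vertices of $Y$, then $ky=\rho(ky)=r(k)y$, which proves (a). For (b), let the edge go from $y\in Y$ to $ys^\epsilon$, where $\epsilon=\pm1$. Then $y=ky'a$ with $a\in A'_{\lk s}$ and $y',y's^\epsilon\in Y$. Hence $c(oy,s^\epsilon)=c(oy',s^\epsilon)=s^\epsilon$, and $ys^\epsilon=\rho(ys^\epsilon)$ lies in $Y$.

Up to the action of $G_0$, only finitely many pairs $(H,Y)$ are needed. So there is a normal subgroup $G_1\le G$ of finite index, contained in $G_0$, such that (a) and (b) hold for all of them and all $k\in G_1$. Let $A$ be the RAAG on the hyperplanes of the special complex $G_1\backslash\widetilde X$, and identify the vertex set of $\widetilde X$ with a subset $\Omega\subseteq A$. Let $x$ be a vertex of $Y$, and let $T$ be the set of labels of edges of $Y$ in this new labelling.

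Since $Y$ is connected, $G_1\cap H\le xA_Tx^{-1}$. Conversely, let $g\in G_1\cap xA_Tx^{-1}$. A geodesic from $x$ to $gx$ lies in $\widetilde X$ and uses only letters of $T$. It stays in $Y$ by (b), so $g\in H$ by (a).
\end{proof}

\begin{theorem}[Herwig--Lascar property]\label{thm:HL}
Let $G$ be a virtually special cubulated group. Every solution in $\wh G$ of a coset system is a limit of solutions in $G$. In particular, a coset system that is solvable in every finite quotient of $G$ is solvable in $G$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{lem:convex} to the conjugates of the subgroups that occur in the system. Write the given solution as $(g_i\gamma_i)$, with $g_i\in\wh G_1$ and $\gamma_i\in G$. Each condition then takes the form $g_i^{-1}g_j\in\overline Hd$, with $H\in\mathcal H$ and $d\in G$. The coset $\overline Hd$ meets the open subgroup $\wh G_1$, so we may choose $d\in G_1$. Let $G_1\cap H=G_1\cap xA_Tx^{-1}$. Then $g_i^{-1}g_jd^{-1}$ lies in the closure of this group, and so
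\[
(g_ix)^{-1}g_j(d^{-1}x)\in\wh A_T,\qquad\text{where } x,\,d^{-1}x\in\Omega .
\]
Corollary \ref{cor:approx} gives $h_i\in G_1$, as close to $g_i$ as we wish, that satisfy all these relations. For them $h_i^{-1}h_jd^{-1}\in G_1\cap xA_Tx^{-1}\le H$. Thus $(h_i\gamma_i)$ is a solution in $G$. The last assertion follows from the compactness of $\wh G$.
\end{proof}

\section{Grothendieck pairs}\label{sec:groth}

We shall need the auxiliary fact that a RAAG cannot be enlarged without changing its profinite completion. We deduce it from linear representations, following the approach of Grothendieck \cite{Gro70} and Lubotzky \cite{Lub80}; for free and surface groups see \cite{JL25}. Grothendieck's theorem \cite[Th\'eor\`eme 1.2]{Gro70} gives the following. \emph{If a homomorphism $H\to G$ of finitely generated groups induces an isomorphism of profinite completions, then for every commutative ring $R$, each homomorphism $H\to\mathrm{GL}_n(R)$ extends uniquely to $G$.}

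Let $M$ be a Euclidean space, and give $W=\R\oplus M\oplus\R$ the quadratic form $q(a,m,c)=|m|^2-2ac$. Let $\Lambda$ be the group of isometries $g$ of the $\R[t]$-module $W[t]$ such that $g(0)=1$. For an isotropic line $\ell\subset W$, let $U_\ell\le\Lambda$ be its pointwise stabiliser. The group $O(q)$ permutes these lines transitively.

Put $\ell_+=\R(1,0,0)$ and $\ell_-=\R(0,0,1)$. An element of $U_{\ell_+}$ acts on $\ell_+^\perp/\ell_+\cong M$ by a polynomial family of orthogonal maps. Such a family is bounded, hence constant, hence trivial. So $U_{\ell_+}\cong tM[t]$ consists of the maps
\[
u(\mu)\colon(a,m,c)\mapsto\big(a+\langle m,\mu\rangle+\tfrac12c|\mu|^2,\ m+c\mu,\ c\big),\qquad\mu\in tM[t].
\]
The next lemma is of the same kind as the theorems of Nagao, Soul\'e and Margaux \cite{Mar09}.

\begin{lemma}[Polynomial isometries]\label{lem:nagao}
The group $\Lambda$ is the free product of the groups $U_\ell$.
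\end{lemma}

\begin{proof}
The leading coefficient of a non-zero isotropic vector $w=(a,m,c)\in W[t]$ spans an isotropic line $\ell(w)$. If $\ell(w)\ne\ell_+$, then $\deg c=\deg w$. So for $\mu\ne0$ the vector $u(\mu)w$ has leading line $\ell_+$ and larger degree than $w$. The same holds for every isotropic line in place of $\ell_+$. Hence a non-empty reduced word in the $U_\ell$ raises the degree of a suitable constant isotropic vector, and is non-trivial.

To prove generation, let $g\in\Lambda$ and $w=g(1,0,0)$. If $w$ is constant, then $g\in U_{\ell_+}$. Otherwise it is enough to lower $\deg w$ by an element of $U_{\ell(w)}$. Change coordinates so that $\ell(w)=\ell_+$, and write $w=(a,m,c)$, with $\deg c<\deg w$. We have $c\ne0$, since otherwise $m=0$ and $w$ would vanish at a complex root of $a$, whereas $g$ is invertible. Write $m=c\nu+m_0$ with $\deg m_0<\deg c$. Then
\[
u(\nu(0)-\nu)\,w=(a',\,m_0+c\nu(0),\,c).
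\]
The middle entry has degree at most $\deg c$. So does $a'$, because the vector is isotropic.
\end{proof}

\begin{proposition}[Extending homomorphisms]\label{prop:extend}
Let $H\to G$ be a homomorphism of finitely generated groups that induces an isomorphism of profinite completions. Then every homomorphism from $H$ to a RAAG $A$ extends to $G$.
\end{proposition}

\begin{proof}
We first recall Agol's observation that $A$ has a faithful orthogonal representation. The group $A$ embeds in a right-angled Coxeter group \cite{DJ00}. Let the Coxeter generators act as reflections for the form whose Gram matrix has entries $1$ on the diagonal, $0$ for commuting pairs, and $-\tau$ for all other pairs. The matrices obtained have entries in $\Z[\tau]$, and $\tau=1$ gives the faithful Tits representation. So for a small transcendental $\tau$ the representation is faithful and the form is positive definite.

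We now use induction on $|V|$, the case $V=\varnothing$ being trivial. Fix $v\in V$, and put $B=A_{V\smallsetminus\{v\}}$ and $L=A_{\lk v}$. Then $A=F(B/L)\rtimes B$, where $F(B/L)$ is the free group on the $B$-conjugates of $v$. Let $M$ be the Euclidean space of matrices containing the above representation, with $B$ acting by conjugation, and let $e\in M$ be the matrix of $v$. The stabiliser of $e$ in $B$ is $L$.

The group $B$ acts on $W$ through $M$. It normalises $\Lambda$ and the subgroups $U_\pm=U_{\ell_\pm}$, each of which is isomorphic to $tM[t]$ as a $B$-module. Let $u_\pm\in U_\pm$ correspond to $te$. The kernel $C$ of $U_+*U_-\to U_+\times U_-$ is free on the commutators $[u,u']$ with $1\ne u\in U_+$ and $1\ne u'\in U_-$. This basis is permuted by $B$, and the orbit of $[u_+,u_-]$ is a copy of $B/L$. So $v\mapsto[u_+,u_-]$ identifies $A$ with a retract of $C\rtimes B\le\Lambda\rtimes B$.

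Let $f\colon H\to A$ be given. By induction, its composite with $A\to B$ extends to $\beta\colon G\to B$. By Grothendieck's theorem, the action of $H$ on $W[t]$ through $\Lambda\rtimes B$ extends to an action $\sigma$ of $G$. By uniqueness of extensions, $\sigma$ coincides with its inverse adjoint, so it preserves $q$. For the same reason it agrees with $\beta$ at $t=0$. Thus $g\mapsto(\sigma(g)\beta(g)^{-1},\beta(g))$ extends $f$ to a homomorphism $G\to\Lambda\rtimes B$.

By Lemma \ref{lem:nagao} we may kill all the $U_\ell$ other than $U_\pm$, and obtain an extension $G\to(U_+*U_-)\rtimes B$. Its composite with the projection to $(U_+\times U_-)\rtimes B$ gives an affine action of $G$ on $(M\oplus M)[t]$. On $H$ this action is the linear one given by $\beta$, so by uniqueness the same is true on $G$. Hence $G$ maps into $C\rtimes B$, which retracts onto $A$.
\end{proof}

\begin{corollary}\label{cor:left}
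Let $A_1$ be a subgroup of finite index in a RAAG $A$, and let $G$ be finitely generated and residually finite. A homomorphism $f\colon A_1\to G$ that induces an isomorphism of profinite completions is an isomorphism.
\end{corollary}

\begin{proof}
Extend the inclusion $A_1\to A$ to $\varphi\colon G\to A$. In the profinite topologies $f(A_1)$ is dense in $G$ and $A_1$ is closed in $A$, so $\varphi(G)=A_1$. We have $\varphi f=\mathrm{id}$. The map $f\varphi$ is the identity on a dense subgroup of the residually finite group $G$, so it is the identity.
\end{proof}

\section{Commuting conjugates of the canonical generators}\label{sec:rigid}

From now on $A=A_\Gamma$ and $V=V(\Gamma)$, and $\Out(A)$ is finite. The main theorems are elementary for $|V|\le1$, so we assume $|V|\ge2$. By the theorem of Laurence and Servatius \cite{Lau95}, finiteness of $\Out(A)$ is equivalent to the following two conditions:
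\begin{enumerate}
\item[(R1)] $\lk v\subseteq\st w$ only if $w=v$;
\item[(R2)] $\Gamma\smallsetminus\st v$ is connected for every $v$.
\end{enumerate}
In this case $\Aut(A)$ is generated by inner automorphisms, inversions of generators and symmetries of $\Gamma$. Condition (R1) implies that no star is the whole graph, that $(\lk v)^\perp=\{v\}$, and that
\begin{equation}\label{eq:stars}
\bigcap_{u\in\lk v}\wh A_{\st u}=\cl v,\qquad\qquad\bigcap_{u\in V}\wh A_{\st u}=1 .
\end{equation}
The next lemma is a profinite counterpart of the rigidity of copies of $\Gamma$ in its extension graph; compare \cite{BKS08,Hua17}.

\begin{lemma}[A common conjugator]\label{lem:rigid}
For $v\in V$ let $x_v\in\wh A$ and $1\ne z_v\in\cl v$. Suppose that the elements $h_v=x_vz_vx_v^{-1}$ commute for adjacent vertices. Then the cosets $Y_v=x_v\wh A_{\st v}$ have a common point.
\end{lemma}

\begin{proof}
Note that $h_v=yz_vy^{-1}$ for every $y\in Y_v$. If $u$ and $v$ are adjacent, then $x_v^{-1}h_ux_v\in\wh A_{\st v}$. Lemma \ref{lem:conj} gives $x_v^{-1}x_u\in\wh A_{\st v}\wh A_{\st u}$, so $Y_u$ meets $Y_v$.

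Fix $w\in V$ and put $B_w=\wh A_{V\smallsetminus\{w\}}$. We claim that some coset $y_wB_w$ meets every $Y_u$. For $u\notin\st w$, the set $Y_u$ lies in a single coset of $B_w$. By (R2) this coset does not depend on $u$; call it $y_wB_w$. Each $u\in\lk w$ has a neighbour outside $\st w$ by (R1). So $Y_u$ meets $y_wB_w$, and hence $h_u\in y_wB_wy_w^{-1}$.

It remains to consider $Y_w$. The set $H=\{x_w^{-1}h_ux_w\mid u\in\lk w\}$ lies in $\wh A_{\lk w}$, because $Y_u$ meets $Y_w$ for these $u$. It has cyclic support $\lk w$, and $y_w^{-1}x_w$ conjugates it into $B_w$. By Lemma \ref{lem:conj}, $y_w^{-1}x_w$ lies in $B_wN_{\lk w}=B_w\wh A_{\st w}$. So $Y_w$ meets $y_wB_w$, and the claim is proved.

Define $R_w(g)=y_w\,r_{V\smallsetminus\{w\}}(y_w^{-1}g)$. This map fixes $y_wB_w$ pointwise and satisfies
\[
R_w(g)^{-1}R_w(g')=r_{V\smallsetminus\{w\}}(g^{-1}g').
\]
It therefore fixes a point of each $Y_u$ and maps $Y_u$ into itself. The composite of all the $R_w$ is constant, since the composite of all the $r_{V\smallsetminus\{w\}}$ is trivial. Its value lies in every $Y_u$.
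\end{proof}

\section{Profinite rigidity}

\subsection*{Prerequisites}

Let $G$ be virtually compact special, and suppose that an open subgroup of $\wh G$ is identified with an open subgroup of $\wh A$. Choose an open normal subgroup $U_0$ of $\wh A$ inside it such that $G\cap U_0$ is the fundamental group of a compact special complex. Let $m$ be the exponent of $\wh A/U_0$, and put
\[
U=U_0\cap\ker\big(\wh A\to(\Z/m)^V\big),\qquad G_0=G\cap U,\qquad Z_v=U\cap\cl v=\cl{v^m}.
\]
Then $U=\wh G_0$, and $G_0$ embeds in a second RAAG $E$, with $\Omega\subseteq E$ and $\rho$ as in Lemma \ref{lem:rho}. We regard $U$ as a subgroup of both $\wh A$ and $\wh E$. In this section the letter $S$ denotes a set of generators of $E$, and $N_S=\wh E_S\times\wh E_{S^\perp}$.

\begin{definition}[Axes and charts]
An \emph{axis} is a subgroup $Z=xZ_vx^{-1}$ of $U$, where $x\in\wh A$ and $v\in V$. It is \emph{rational} if $Z\cap G_0\ne1$. A \emph{chart} for $Z$ is a pair $(y,S)$, with $y\in\wh\Omega$ and $S$ irreducible, such that $Z=U\cap y\wh E_Sy^{-1}$ and every non-trivial element of $Z$ has cyclic support $S$ in $\wh E$.
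\end{definition}

Let $(y,S)$ be a chart for $Z$. By Lemma \ref{lem:conj}, the charts for $Z$ are the pairs $(y',S)$ with $y'\in\wh\Omega\cap yN_S$. For $g\in U$, the pair $(gy,S)$ is a chart for $gZg^{-1}$.

\begin{lemma}[Axes are parabolic]\label{lem:chart}
Every axis $Z$ has a chart. It is rational if and only if it has a chart $(y,S)$ with $y\in\Omega$. In that case $G_0\cap Z$ is infinite cyclic and dense in $Z$.
\end{lemma}

\begin{proof}
We may change the embedding $U\le\wh A$ by an inner automorphism of $\wh A$, and so assume that $Z=Z_v$. Fix a prime $p$, and let $z$ generate the Sylow $p$-subgroup of $Z$. Let $S$ be the cyclic support of $z$ in $\wh E$. By Lemma \ref{lem:par}(1), $z$ lies in $P=y\wh E_Sy^{-1}$ for some $y\in\wh\Omega$. Let $P=P_1\times\dots\times P_k$ be the decomposition given by the irreducible join factors of $S$, and put $P'=y\wh E_{S^\perp}y^{-1}$.

The centraliser of $z$ in $U$ is $C=U\cap\wh A_{\st v}$. It contains $Z_u$ for $u\in\lk v$, so its centre is $Z$ by \eqref{eq:stars}. By Lemma \ref{lem:conj} we also have $C\le P_1\times\dots\times P_k\times P'$. By Lemma \ref{lem:par}(3), all components of the elements of some open subgroup $C'\le C$ lie in $U$. These components commute with $z$, so they lie in $C$.

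Take a non-trivial power of $z$ in $C'$. Its components in $P_1,\dots,P_k$ are non-trivial pro-$p$ elements, and they are central in $C$. They generate a copy of $\Z_p^k$ in the procyclic group $Z$. Hence $k=1$ and $S$ is irreducible.

Next we show that $U\cap P\le Z$. Let $u\in\lk v$, and let $z'$ be a non-trivial pro-$p$ element of $Z_u\cap C'$. Write $z'=ab$ with $a\in C\cap P$ and $b\in C\cap P'$. By Lemma \ref{lem:irr} the group $\cl{a,z}$ is procyclic. After replacing $z'$ by a power we may assume that $a\in\cl z$. Then $b=a^{-1}z'$ is an element of $\cl u\times\cl v$ with non-trivial first coordinate, so its centraliser in $\wh A$ lies in $\wh A_{\st u}$. Since $U\cap P$ centralises $b$, it lies in $\wh A_{\st u}$. This holds for every $u\in\lk v$, so $U\cap P\le Z$ by \eqref{eq:stars}.

By Lemma \ref{lem:par}(2), $U\cap P$ is conjugate to the completion $\wh H$ of a finitely generated subgroup $H\le G_0$. As $\wh H$ is procyclic, non-trivial and torsion-free, $H\cong\Z$. Thus $U\cap P\cong\wh\Z$ contains an open subgroup of every Sylow subgroup of $Z$. The projection of $Z$ to the torsion-free group $P'$ is therefore trivial, and $Z=U\cap P$. By Lemma \ref{lem:irr}, $(y,S)$ is a chart. If $y\in\Omega$, then $G_0\cap Z=H$ is cyclic and dense in $Z$.

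Conversely, let $1\ne g\in G_0\cap Z$. The element $g$ is conjugate in $\wh E$ to $r_S(g)\in E_S$. RAAGs are conjugacy separable \cite{Min12}, so $g\in y'E_Sy'^{-1}$ for some $y'\in E$. By Lemma \ref{lem:par}(1) we may take $y'\in\Omega$. Then $y'\in yN_S$ by Lemma \ref{lem:conj}, and $(y',S)$ is a chart.
\end{proof}

\begin{lemma}[Simultaneous conjugacy]\label{lem:sim}
Let $Z_1,\dots,Z_n$ be rational axes, and let $g\in U$ be such that every $gZ_ig^{-1}$ is rational. Then there is $h\in G_0$ with $hZ_ih^{-1}=gZ_ig^{-1}$ for all $i$.
\end{lemma}

\begin{proof}
Choose charts $(y_i,S_i)$ for $Z_i$ and $(y_i',S_i)$ for $gZ_ig^{-1}$, with $y_i,y_i'\in\Omega$. Then $y_i'^{-1}gy_i\in N_{S_i}$. Corollary \ref{cor:approx}, applied to $1$ and $g$, gives $h\in G_0$ with $y_i'^{-1}hy_i\in N_{S_i}$ for all $i$.
\end{proof}

\subsection*{Rational points}

Let $\D$ be the set of all $x\in\wh A$ such that $xZ_vx^{-1}$ is rational for every $v\in V$. It is invariant under left multiplication by $G_0$. The next lemma is where all the cycles of $\Gamma$ are closed up.

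\begin{lemma}[Existence and uniqueness]\label{lem:D}
Every coset $Ux$ meets $\D$ in exactly one $G_0$-orbit.
\end{lemma}

\begin{proof}
Choose a chart $(y_v,S_v)$ for each axis $xZ_vx^{-1}$, and let $e=\{u,v\}$ be an edge of $\Gamma$. The axis $xZ_ux^{-1}$ centralises $xZ_vx^{-1}$, so it lies in $y_vN_{S_v}y_v^{-1}$. By Lemma \ref{lem:conj}, $S_u\subseteq S_v\cup S_v^\perp$, and there is a point
\[
y_e\in y_uN_{S_u}\cap y_vN_{S_v}.
\]
Replacing $y_e$ by $\rho(y_e)$, we may assume that $y_e\in\wh\Omega$. So $(y_e,S_u)$ and $(y_e,S_v)$ are charts for the two axes. Neither axis contains the other, so $S_u\not\subseteq S_v$. Since $S_u$ is irreducible, $S_u\subseteq S_v^\perp$.

By \eqref{eq:stars} and compactness, there is an open normal subgroup $M\le U$ of $\wh A$ with $\bigcap_vM\wh A_{\st v}\subseteq U$. Each of the points $y_v,y_e$ is a $U$-translate of a point of $\Omega$. By Corollary \ref{cor:approx} we can replace them by points $y_v',y_e'\in\Omega$ such that $y_v'=k_vy_v$ with $k_v\in M$, and $y_e'\in y_v'N_{S_v}$ whenever $v\in e$.

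The axis $Z_v'=k_vxZ_vx^{-1}k_v^{-1}$ has the chart $(y_v',S_v)$, so it is rational. For $e=\{u,v\}$, the axes $Z_u'$ and $Z_v'$ have the charts $(y_e',S_u)$ and $(y_e',S_v)$, so they commute. By Lemma \ref{lem:rigid} there is a point $x'\in\bigcap_vk_vx\wh A_{\st v}$. Then $x'Z_vx'^{-1}=Z_v'$ for all $v$, so $x'\in\D$. By the choice of $M$ we have $x'\in Ux$.

For uniqueness, let $x,gx\in\D$ with $g\in U$. By Lemma \ref{lem:sim} there is $h\in G_0$ such that $x^{-1}h^{-1}gx$ normalises every $Z_v$. This element is trivial by \eqref{eq:stars}, so $g=h\in G_0$.
\end{proof}

\begin{lemma}[Lines and squares]\label{lem:lines}
Let $x\in\D$ and $v\in V$.
\begin{enumerate}
\item The set $\D\cap x\cl v$ meets $Uxv^i$ for every $i\in\Z$.
\item If $u\in\lk v$ and $xv^\lambda,xu^\mu\in\D$, where $\lambda,\mu\in\wh\Z$, then $xv^\lambda u^\mu\in\D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $y\in\wh A$, and that $yZ_wy^{-1}$ is rational for all $w$ in a subset $J\subseteq V$. Choose $g\in U$ with $gy\in\D$. By Lemma \ref{lem:sim} there is $h\in G_0$ such that the point $h^{-1}gy$ of $\D\cap Uy$ lies in $y\bigcap_{w\in J}\wh A_{\st w}$.

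For (1), take $y=xv^i$ and $J=\lk v$, and use \eqref{eq:stars}. For (2), take $y=xv^\lambda u^\mu$ and $J=\st u\cup\st v$. The axes of $y$ indexed by $\st u$ are those of $xv^\lambda$, and the axes indexed by $\st v$ are those of $xu^\mu$, so all are rational. The intersection lies in $\cl u\cap\cl v=1$, and hence $y\in\D$.
\end{proof}

\subsection*{Isomorphism and commensurability}

For $\lambda=(\lambda_v)\in(\wh\Z^\times)^V$, let $d_\lambda$ be the automorphism of $\wh A$ given by $v\mapsto v^{\lambda_v}$.

\begin{theorem}[Profinite rigidity]\label{thm:iso}
Let $A$ be a RAAG with $\Out(A)$ finite, and let $G$ be a virtually compact special group. If $\theta\colon\wh G\to\wh A$ is an isomorphism, then $\theta(G)=x\,d_\lambda(A)\,x^{-1}$ for some $x\in\wh A$ and $\lambda\in(\wh\Z^\times)^V$. In particular, $G\cong A$.
\end{theorem}

\begin{proof}
Identify $\wh G$ with $\wh A$ by $\theta$. The group $G$ normalises $G_0$, so it preserves $\D$, and it maps onto $\wh A/U$. By Lemma \ref{lem:D}, $\D=Gx$ for some $x$. Put $G'=x^{-1}Gx$, so that $G'=\{a\in\wh A\mid xa\in\D\}$.

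By Lemma \ref{lem:lines}(1), $G'\cap\cl v$ maps onto $\cl v/Z_v$. By Lemma \ref{lem:chart}, $G'\cap Z_v$ is cyclic and dense in $Z_v$. So $G'\cap\cl v$ is a dense, torsion-free, virtually cyclic subgroup of $\cl v$. It is therefore generated by $v^{\lambda_v}$ for some $\lambda_v\in\wh\Z^\times$. Now $d_\lambda$ restricts to a homomorphism $A\to G'$ that induces an isomorphism of profinite completions. By Corollary \ref{cor:left}, $G'=d_\lambda(A)$.
\end{proof}

\begin{corollary}[Automorphisms]\label{cor:out}
If $\Out(A_\Gamma)$ is finite, then $\Out(\wh A_\Gamma)\cong(\wh\Z^\times)^{V}\rtimes\Aut(\Gamma)$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:iso} with $G=A$. Up to an inner automorphism and some $d_\lambda$, every automorphism of $\wh A$ preserves $A$. By the description of $\Aut(A)$ in Section \ref{sec:rigid}, the group $(\wh\Z^\times)^V\rtimes\Aut(\Gamma)$ maps onto $\Out(\wh A)$. This map is injective, since that group acts faithfully on the abelianisation $\wh\Z^V$.
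\end{proof}

\begin{theorem}[Commensurability]\label{thm:comm}
Let $A$ be a RAAG with $\Out(A)$ finite, and let $G$ be a virtually compact special group. If $\wh G$ and $\wh A$ have isomorphic open subgroups, then $G$ and $A$ have isomorphic subgroups of finite index.
\end{theorem}

\begin{proof}
We show that $G_0\cong A\cap U$, by constructing an action of $A$ on $\D$ that commutes with $G_0$.

Let $Q=\wh A/U$. For $q\in Q$ and $v\in V$, choose $x\in\D\cap q$ and put
\[
I_v(q)=\{\lambda\in\wh\Z\mid xv^\lambda\in\D\}.
\]
By Lemma \ref{lem:D} this set does not depend on $x$. By Lemmas \ref{lem:chart} and \ref{lem:D}, $I_v(q)\cap m\wh\Z$ is a cyclic group that is dense in $m\wh\Z$. By Lemma \ref{lem:lines}(1), $I_v(q)$ meets every residue class modulo $m$. By both parts of that lemma, $I_v(q)\subseteq I_v(qu)$ for $u\in\lk v$, and equality holds because $u$ has finite order in $Q$.

Fix $v$, and choose a point $q$ in each orbit of $A_{\st v}$ on $Q$. By the choice of $U$, this orbit is the disjoint union of the sets $qv^iA_{\lk v}$ for $0\le i<m$. Put $\lambda_0=0$. For $0<i<m$ choose $\lambda_i\in I_v(q)$ congruent to $i$ modulo $m$, and let $\lambda_m$ generate $I_v(q)\cap m\wh\Z$. Define
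\[
c(q',v)=v^{\lambda_{i+1}-\lambda_i}\qquad\text{for } q'\in qv^iA_{\lk v},\quad 0\le i<m .
\]
Doing this for every $v$ gives a labelled cocycle. All exponents are congruent to $1$ modulo $m$, so $c(q',a)\in Ua$ for all $q'$ and $a$. Hence
\[
x*a=x\,c(Ux,a)
\]
is a continuous right action of $\wh A$ on itself. It commutes with left multiplication by $U$, and $x*a\in Uxa$.

For $q'\in qv^iA_{\lk v}$ we have $I_v(q')=I_v(qv^i)=I_v(q)-\lambda_i$, and this set contains $\lambda_{i+1}-\lambda_i$. So $x\mapsto x*v$ maps the $G_0$-orbit $\D\cap q'$ onto the $G_0$-orbit $\D\cap q'v$. Thus $\D*A=\D$.

The action of $\wh A$ is transitive. Indeed, on the line $x\cl v$ the element $v$ permutes the $m$ cosets of $Z_v$ cyclically, and $v^m$ acts as translation by a topological generator of $Z_v$. So $x*\cl v=x\cl v$. Every orbit is therefore closed and invariant under right multiplication by $A$, and so equals $\wh A$.

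Fix $x\in\D$, and define $f\colon U\to U$ by $x*a=f(a)x$. This is a continuous homomorphism. It is onto, by transitivity and because $x*a\in Uxa$. Finitely generated profinite groups are Hopfian, so $f$ is an automorphism. By Lemma \ref{lem:D} it maps $A\cap U$ into $G_0$. The resulting homomorphism $A\cap U\to G_0$ induces an isomorphism of profinite completions, and it is an isomorphism by Corollary \ref{cor:left}.
\end{proof}

We finish by showing that compactness is needed in both theorems. The construction is that of Platonov and Tavgen' \cite{PT86}.

\begin{example}\label{ex}
Let $\Gamma$ be the join of two cycles of length eight. It satisfies (R1) and (R2), and $A_\Gamma=B\times B$, where $B$ is the RAAG of the cycle. The group $B$ retracts onto the free group $F_4$ generated by alternate vertices. In turn $F_4$ maps onto Higman's group $Q$, which is infinite and finitely presented, has no non-trivial finite quotients, and satisfies $H_2(Q,\Z)=0$.

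The fibre product $P=B\times_QB$ is finitely generated, and its inclusion in $A_\Gamma$ induces an isomorphism of profinite completions \cite[Theorem 5.1]{BG04}. It retracts onto $F_4\times_QF_4$, which is not finitely presented \cite{Gru78}. So $P$ is the fundamental group of a non-compact special cube complex and has the same finite quotients as $A_\Gamma$, but it is not commensurable with $A_\Gamma$.
\end{example}

\end{document}
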